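\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal A}
\newcommand{\sn}{\mathsf n}
\newcommand{\sd}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\step}[1]{\begin{flushleft}{\bf\underline{#1}}\end{flushleft}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Non-uniqueness below $L^{3/2}$]{A two-beam instability and non-uniqueness for the forced Landau-Coulomb equation near equilibrium}
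\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially homogeneous Landau-Coulomb equation with a source term. For every $p<3/2$ we construct a source, arbitrarily small in $L^1_tL^p_v$, for which the Maxwellian initial datum gives rise to a continuum of global solutions. These solutions are positive, smooth for positive times, and uniformly close to the Maxwellian in $L^p$. They conserve mass, momentum and energy, and satisfy the entropy identity. The exponent $3/2$ is sharp: the solutions are bounded in $L^{3/2}$, while continuity in time with values in a weighted $L^{3/2}$ space implies uniqueness for every source. The proof rests on a linear instability of the collision operator at a pair of cold Maxwellian beams.

For the equation without source, we deduce that no norm makes the flow non-expanding, even up to an exponential factor and for smooth data that are $L^p$-close to equilibrium.
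\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Collisions between charged particles in a plasma are described by the Landau-Coulomb operator. This paper concerns uniqueness for the spatially homogeneous equation with a prescribed source $S$,
\begin{equation}\label{eq:landau}
\partial_t f=\Q(f,f)+S,\qquad (t,v)\in(0,\infty)\times\R^3 .
\end{equation}
Here $f\ge0$ is the velocity distribution, and
\[
\Q(g,f)=\nabla\cdot\big(A[g]\nabla f-f\nabla a[g]\big)=A[g]:\nabla^2f+gf,
\]
with the non-local coefficients
\[
A[g]=\mathsf k*g,\qquad \mathsf k(z)=\frac1{8\pi|z|}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big),\qquad a[g]=\operatorname{tr}A[g]=\frac1{4\pi|z|}*g .
\]

For $S=0$, existence and regularity are now well understood. Villani \cite{Villani} constructed global H-solutions for data of finite mass, energy and entropy, and Desvillettes \cite{Desvillettes} proved that they are weak solutions. Guillen and Silvestre \cite{GS} showed that the Fisher information decreases, so that smooth solutions do not blow up. Solutions that become smooth instantly were then obtained for data in weighted $L^{3/2}$ \cite{GGL2}, and for data with finite entropy and enough moments \cite{DGGL,Ji}. Xu \cite{Xu} recently proved an a priori $L^\infty$ bound at positive times that depends only on mass, energy and entropy.

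Uniqueness, by contrast, stops at the scaling of $L^{3/2}$. Fournier \cite{Fournier} proved it in $L^1_tL^\infty_v$, and Chern and Gualdani \cite{CG} in $L^\infty_tL^p_v$ for $p>3/2$, under further conditions on the datum. He, Ji and Luo \cite{HJL} treated a logarithmic modification of $H^{-1/2}$. The method of \cite{AGS} was used in \cite{GuSun} to reach $L^{3/2}$. Tabary \cite{Tabary} proved a weak-strong principle. For an isotropic model of the equation, flexibility of very weak solutions was shown in \cite{GGN}.

Near equilibrium, Golding, Gualdani and Loher \cite{GGL} proved existence and uniqueness of a global classical solution for data that are close to the Maxwellian in $L^p$, for any $p>3/2$. They expected the same to hold for $p$ arbitrarily close to $1$. The works above settle existence and smoothing in that range. What remains is whether the exponent $3/2$, which is no obstruction to regularity, is an obstruction to uniqueness.

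\medskip

We show that it is one as soon as a small source is allowed. The mechanism can be seen in the following heuristic computation. Take two very cold Maxwellian beams of mass $K$, whose mean velocities are at distance $d$. Collisions within a beam are much faster than collisions between the beams. Each beam therefore stays Maxwellian and moves as a whole, with the drift $2\nabla a$ generated by the other one. Hence
\begin{equation}\label{eq:heuristic}
\dot d=-\frac{K}{\pi d^2},\qquad\text{and a small variation of $d$ obeys}\qquad \dot{\delta d}=\frac{2K}{\pi d^3}\,\delta d .
\end{equation}
Coulomb friction decreases with the relative velocity, as in Dreicer's runaway effect \cite{Dreicer}. If a source keeps the beams cold and in place, then $\delta d$ grows exponentially. We prove this instability for the full linearized operator, and insert it into a Maxwellian background at the scale $|v|\sim\sqrt t$. The passage from an unstable self-similar profile to non-uniqueness is due to Jia and \v Sver\'ak \cite{JS}. It was carried out with a force by Vishik \cite{Vishik} for the Euler equations, and by Albritton, Bru\'e and Colombo \cite{ABC} for Leray solutions of the Navier-Stokes equations. Our main theorem is the counterpart of these results for H-solutions.

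We write $\brak v=(1+|v|^2)^{1/2}$ and $\norm{f}_{L^p_m}^p=\int|f|^p\brak v^m\dd v$, and denote the Schwartz class by $\Sch$. The Maxwellian $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ satisfies $\Q(\mu,\mu)=0$ and the normalization
\begin{equation}\label{eq:normalization}
\int_{\R^3}(1,v,|v|^2)\,f\dd v=(1,0,3).
\end{equation}
Linear combinations of $1,v_1,v_2,v_3,|v|^2$ are called collision invariants. The main result is the following.

\begin{theorem}\label{thm:main}
Fix $1\le p<\frac32$, $m\ge0$ and $\delta>0$. There is a source $S\in C^\infty((0,\infty);\Sch)$, which vanishes for $t\ge\delta$ and satisfies
\[
\int_{\R^3}(1,v,|v|^2)\,S(t)\dd v=0\quad\text{for all }t>0,\qquad \int_0^\infty\norm{S(t)}_{L^p_m}\dd t\le\delta,
\]
such that \eqref{eq:landau} has a continuum of distinct global classical solutions with initial datum $\mu$. Each of them satisfies
\[
\sup_{t>0}\norm{f(t)-\mu}_{L^p_m}\le\delta,\qquad \norm{f(t)}_{L^\infty}\le C\Big(1+\frac1t\Big),\qquad \sup_{t>0}\norm{f(t)}_{L^{3/2}_k}\le C(k)\quad\text{for all }k\ge0 .
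\]
\end{theorem}

The solutions lie exactly at the border of the known uniqueness classes. Their $L^\infty$ norm just fails to be integrable in time, and they are bounded, but not continuous at $t=0$, in $L^{3/2}$. The next theorem shows that no source can do better. It is close to the unforced result of \cite{GuSun}, and like \cite{AGS,HJL} it uses a negative Sobolev norm. We include a proof because we need it for arbitrary $S$.

\begin{theorem}\label{thm:uniqueness}
Let $f,g\in C^1((0,T];\Sch)\cap C([0,T];L^{3/2}_{9/2})$ be non-negative solutions of \eqref{eq:landau} with the same source and the same initial datum. If $f(t)\not\equiv0$ for every $t\in[0,T]$, then $f=g$.
\end{theorem}

The source in Theorem \ref{thm:main} changes sign and is singular at $t=0$. We do not know how to remove it, and uniqueness for $S=0$ and general data in $L^p$, $p<3/2$, remains open. However, the source cancels in the equation for the difference of two solutions. So uniqueness cannot follow from that equation together with positivity, the conservation laws, finite entropy dissipation and the bounds in Theorem \ref{thm:main}. The same cancellation gives a statement about the unforced flow.

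\begin{corollary}\label{cor:contraction}
Let $\norm\cdot$ be any norm on the space of Schwartz functions with zero mass, momentum and energy that is continuous for the Schwartz topology. Fix $1\le p<\frac32$, $m\ge0$ and $\delta,L>0$. There are positive $f_{in},g_{in}\in\Sch$, satisfying \eqref{eq:normalization} and within distance $\delta$ of $\mu$ in $L^p_m$, such that the corresponding solutions of \eqref{eq:landau} with $S=0$ satisfy
\[
\norm{f(t)-g(t)}>e^{Lt}\norm{f_{in}-g_{in}}\qquad\text{for some }t>0 .
\]
\end{corollary}

This covers Lebesgue and Sobolev norms of any order with polynomial weights, and the Wasserstein distance $W_1$. It also covers the Fourier metric in which the Boltzmann equation for Maxwell molecules is non-expanding \cite{TV}.

\medskip

In Theorem \ref{thm:main}, a global classical solution with datum $\mu$ means a function $f$ with the following properties:
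\begin{itemize}
\item $f\in C^\infty((0,\infty);\Sch)$ is positive and solves \eqref{eq:landau} pointwise;
\item $f\in C([0,\infty);L^q_k)$ for all $1\le q<3/2$ and $k\ge0$, and $f(0)=\mu$;
\item $f(t)$ satisfies \eqref{eq:normalization} for all $t\ge 0$;
\item for all $t>0$, with absolutely convergent integrals,
\begin{equation}\label{eq:entropy}
\int f(t)\log f(t)\dd v+\int_0^tD(f)\dd t'=\int\mu\log\mu\dd v+\int_0^t\!\!\int S\log f\dd v\dd t',
\end{equation}
where $D(f)=\frac12\iint ff_*\,|\mathsf k(v-v_*)^{1/2}(\nabla\log f-\nabla\log f_*)|^2\dd v\dd v_*$ and $f_*=f(v_*)$.
\end{itemize}
In particular, $f$ is an H-solution of the forced equation. Theorem \ref{thm:main} and Corollary \ref{cor:contraction} both follow from a more precise statement, in which the solutions agree to any prescribed order at $t=0$. We set $\omega(t)=\min(t,1)$.

\begin{proposition}\label{prop:main}
Fix $N\ge4$. There are $T_0\in(0,1)$ and $C_0>0$ such that the following holds for every $T\in(0,T_0]$. There is $B\in C^\infty((0,\infty);\Sch)$ satisfying \eqref{eq:normalization}, with $B\ge\mu/2$ and $B=\mu$ for $t\ge T$, such that $S:=\partial_tB-\Q(B,B)$ obeys
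\begin{equation}\label{eq:BS}
|B-\mu|+t|S|\le C_0\big(t^{-1}e^{-|v|^2/t}+t^{1/2}\mu^{1/4}\big).
\end{equation}
Moreover, there are $s_0>0$ and pairwise distinct solutions $f_s\in C^\infty((0,\infty);\Sch)$, $|s|\le s_0$, of \eqref{eq:landau} and \eqref{eq:normalization}, such that
\begin{equation}\label{eq:flat}
|\nabla^j(f_s-B)|\le C(j,T)\,|s|\,\omega(t)^{N-j/2}\mu^{1/4}\qquad\text{for all }j\ge0 .
\end{equation}
Finally, $|f_s-B|\le\mu/4$ for $t\le T$, and $\log(f_s/\mu)$ is bounded on $I\times\R^3$ for every compact $I\subset(0,\infty)$.
\end{proposition}

The main difficulty is that the operator linearized at two beams is far from self-adjoint. For beams of width $r$, the rate in \eqref{eq:heuristic} is of order $K$, while each beam heats the other at the relative rate $Kr^{-2}$. We use the still faster relaxation inside each beam, of order $Kr^{-3}$, to close a system for the masses, momenta and energies of the two beams. Combined with a weighted $L^2$ estimate, this system yields an invariant cone of growing solutions. The argument is carried out directly on the time-dependent problem.

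Section \ref{sec:prelim} collects identities and known estimates. The background $B$ is defined in Section \ref{sec:background}, and the instability is proved in Section \ref{sec:instability}. Section \ref{sec:linear} solves the linearized equation from $t=0$. Section \ref{sec:nonlinear} proves Proposition \ref{prop:main}, Theorem \ref{thm:main} and Corollary \ref{cor:contraction}. Section \ref{sec:uniqueness} proves Theorem \ref{thm:uniqueness}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Identities for the collision operator}
The linearization of the collision operator at $g$ is
\[
\LL_gh=\Q(g,h)+\Q(h,g).
\]
Integrating by parts and using $\nabla\cdot A[g]=\nabla a[g]$, we obtain
\begin{equation}\label{eq:weak}
\int\psi\,\LL_gh\dd v=\iint h(v)g(v_*)\,\TT\psi(v,v_*)\dd v\dd v_*,
\end{equation}
where, with $z=v-v_*$,
\[
\TT\psi(v,v_*)=\mathsf k(z):\big(\nabla^2\psi(v)+\nabla^2\psi(v_*)\big)-\frac{z\cdot(\nabla\psi(v)-\nabla\psi(v_*))}{2\pi|z|^3}.
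\]
Note that $|\TT\psi|\le C\norm{\nabla^2\psi}_{L^\infty}|z|^{-1}$. Also, $\TT\psi(v,v_*)=0$ if $\psi$ equals one and the same collision invariant near $v$ and near $v_*$. Another integration by parts gives, for a weight $W$,
\begin{equation}\label{eq:weight}
\int\varphi\,\Q(g,W\varphi)\dd v=-\int WA[g]\nabla\varphi\cdot\nabla\varphi\dd v+\frac12\int\varphi^2\,\Q(g,W)\dd v .
\end{equation}

We have $|A[g]|\le a[|g|]\le C(\norm g_{L^1}+\norm g_{L^2})$. Since $\mathsf k(v-v_*)v=\mathsf k(v-v_*)v_*$, we also have
\begin{equation}\label{eq:Av}
|A[g]v|+|A[g]v\cdot v|\le 2a\big[\brak\cdot^2|g|\big].
\end{equation}
Expanding the derivatives,
\begin{equation}\label{eq:expand}
\Q(g,\mu\rho)=\mu\Big(A[g]:\nabla^2\rho-2A[g]v\cdot\nabla\rho+\rho\,\big(A[g]v\cdot v-a[g]+g\big)\Big),
\end{equation}
and therefore
\begin{equation}\label{eq:pointwise}
|\Q(g,\mu\rho)|\le C\norm\rho_{C^2}\,\mu\,\Big(a\big[\brak\cdot^2|g|\big]+|g|\Big).
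\end{equation}

\subsection{Preliminary results}
Let $\HH_0$ and $\HH_\sigma$ be the Hilbert spaces with norms
\[
|\psi|_0^2=\int\mu\psi^2\dd v,\qquad |\psi|_\sigma^2=\int\mu\big(A[\mu]\nabla\psi\cdot\nabla\psi+\brak v^{-1}\psi^2\big)\dd v .
\]
The dual norm is $\norm R_*=\sup\{\int R\psi\dd v:|\psi|_\sigma\le1\}$. We denote by $P$ the orthogonal projection in $\HH_0$ onto the collision invariants. The following coercivity estimate is stated in \cite{Guo} for the unknown $\sqrt\mu\,\psi$, in an equivalent norm.

\begin{theorem}[{\cite[Lemma 3, Corollary 1 and Lemma 5]{Guo}}]\label{thm:guo}
Uniformly in $x,v\in\R^3$,
\begin{equation}\label{eq:Amu}
A[\mu](v)x\cdot x\simeq\brak v^{-3}\big(|x|^2+|v\times x|^2\big).
\end{equation}
Moreover, there is $c_0>0$ such that for all $\psi\in\HH_0\cap\HH_\sigma$,
\[
\int\psi\,\LL_\mu(\mu\psi)\dd v\le-c_0|\psi-P\psi|_\sigma^2 .
\]
\end{theorem}

Splitting $x$ into its components parallel and orthogonal to $v$, we deduce from \eqref{eq:Av} and \eqref{eq:Amu} the matrix inequality
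\begin{equation}\label{eq:compare}
A[|g|]\le C\norm{\brak\cdot\, a\big[\brak\cdot^2|g|\big]}_{L^\infty}A[\mu].\qquad\text{In particular,}\quad A[\mu|\psi|]\le C|\psi|_0A[\mu].
\end{equation}
The next lemma is a version of the trilinear estimate of \cite{Guo}. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:trilinear}
There is $C>0$ such that $\norm{\Q(\mu\psi_1,\mu\psi_2)}_*\le C|\psi_1|_0|\psi_2|_\sigma$.
\end{lemma}

\begin{lemma}\label{lem:cauchy}
Let $B\ge\mu/2$ with $B/\mu\in C([t_1,t_2];C^2_b)$. Given $\psi(t_1)\in\HH_0$ and $R\in L^2(t_1,t_2;\HH_\sigma^*)$, the equation $\partial_th=\LL_Bh+R$ has a unique solution $h=\mu\psi$ with $\psi\in C([t_1,t_2];\HH_0)\cap L^2(t_1,t_2;\HH_\sigma)$. It depends linearly and continuously on $(\psi(t_1),R)$. If $R$ annihilates the collision invariants, then $h$ has constant mass, momentum and energy.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:trilinear}, the form $\int\psi'\LL_B(\mu\psi)\dd v$ is bounded on $\HH_0\cap\HH_\sigma$. By \eqref{eq:weight} with $W=\mu$ and by \eqref{eq:pointwise},
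\[
\int\psi\,\LL_B(\mu\psi)\dd v\le-\tfrac12|\psi|^2_\sigma+C|\psi|_0^2 .
\]
So the theorem of J.-L. Lions on variational parabolic problems applies. The last claim follows from \eqref{eq:weak}.
\end{proof}

\section{The Background and the Source}\label{sec:background}

The construction has three parameters, chosen in this order: a large amplitude $K$, a small width $r$, and a small time $T_0$. We fix $T\in(0,T_0]$. With $e_3=(0,0,1)$, define
\[
F_\pm(\xi)=r^{-3}\mu\Big(\frac{\xi\mp e_3}r\Big),\qquad F=F_++F_-,\qquad G(t,v)=\frac Kt\,F\Big(\frac v{\sqrt t}\Big).
\]
The function $G$ has mass $2Kt^{1/2}$, zero momentum, and second moment $2K(1+3r^2)t^{3/2}$. To restore \eqref{eq:normalization}, fix radial $\eta_0,\eta_2\in C_c^\infty(\{|v|<1\})$ with $\int(1,|v|^2)\eta_0=(1,0)$ and $\int(1,|v|^2)\eta_2=(0,1)$, and put
\[
b=\mu-2Kt^{1/2}\eta_0-2K(1+3r^2)t^{3/2}\eta_2 .
\]
We take $K\sqrt{T_0}$ small. Then, for $t\le T_0$,
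\begin{equation}\label{eq:b}
\mu/2\le b\le2\mu,\qquad \norm{b/\mu}_{C^j}\le C_j,
\end{equation}
with absolute constants $C_j$. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. We define
\[
B=\mu+\zeta(t/T)\,(b+G-\mu),\qquad S=\partial_tB-\Q(B,B).
\]

\begin{lemma}\label{lem:background}
The function $B$ satisfies \eqref{eq:normalization}, $B\ge\mu/2$, and $B=\mu$ for $t\ge T$. The source $S$ has zero mass, momentum and energy, and vanishes for $t\ge T$. With constants that depend on $K$ and $r$ but not on $T$, the bound \eqref{eq:BS} holds, and
\begin{equation}\label{eq:Bbounds}
|\nabla^j(B/\mu)|\le C_j\,\omega^{-1-j/2},\qquad |\nabla^jA[B]|\le C_j\,\omega^{-j/2},\qquad a\big[\brak\cdot^2B\big]\le C\brak v^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The first two sentences follow from the definitions. For $r\le1/2$ we have
\[
|\partial_t^i\nabla^jG|\le C\,t^{-1-i-j/2}e^{-|v|^2/t}.
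\]
This gives \eqref{eq:Bbounds} and the bound on $B-\mu$ in \eqref{eq:BS}. Next write
\[
S=\partial_t(B-\mu)-\Q(B,B-\mu)-\Q(B-\mu,\mu).
\]
We use the non-divergence form of $\Q$, the boundedness of $A[B]$, and $|\partial_t\zeta(t/T)|\le C/t$. The result is $|S|\le C(t^{-2}e^{-|v|^2/t}+t^{-1/2}\brak v^2\mu)$, which completes \eqref{eq:BS}.
\end{proof}

\section{Linear Instability of Two Cold Beams}\label{sec:instability}

In this section $0<t\le T/2$, so that $B=b+G$. The symbols $\lesssim$ and $O(\cdot)$ and the letter $C$ refer to absolute constants, independent of $K$, $r$, $T$ and $t$. Constants that depend on $r$ are written $C_r$.

Let $h$ solve $\partial_th=\LL_Bh$ on a compact subinterval of $(0,T/2]$, as in Lemma \ref{lem:cauchy}. We pass to the variables $\tau=\log t$ and $\xi=v/\sqrt t$, and set
\[
H(\tau,\xi)=t\,h(t,v),\qquad \tilde b(\tau,\xi)=t\,b(t,v),\qquad\tilde\mu(\tau,\xi)=\mu(v).
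\]
Then $A[\tilde b](\xi)=A[b](v)$, and
\begin{equation}\label{eq:H}
\partial_\tau H=H+\tfrac12\xi\cdot\nabla H+K\LL_FH+\LL_{\tilde b}H .
\end{equation}
We measure $H$ with a weight that consists of the two beams and a low, slowly varying floor:
\[
W=F+w,\qquad w=r^{20}\,\theta\,\tilde\mu,\qquad\theta=\brak{r\xi}^{-4}+t^2 .
\]
Put
\[
\varphi=\frac HW,\qquad \EE=\int W\varphi^2\dd\xi,\qquad\DD=\int WA[\tilde b]\nabla\varphi\cdot\nabla\varphi\dd\xi .
\]
On compact time intervals, $W/\tilde\mu$ is bounded above and below and has bounded derivatives in $(t,v)$. So $\varphi$ is an admissible test function and $\EE$ is absolutely continuous.

Fix $\chi\in C_c^\infty(\{|\xi|<1\})$ equal to $1$ for $|\xi|\le1/2$. Let $V$ be the ten-dimensional space of functions
\begin{equation}\label{eq:V}
\psi(\xi)=\sum_\pm\chi(\xi\mp e_3)\big(\alpha_\pm+\beta_\pm\cdot(\xi\mp e_3)+\gamma_\pm|\xi\mp e_3|^2\big),
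\end{equation}
with $\alpha_\pm,\gamma_\pm\in\R$ and $\beta_\pm\in\R^3$. The local masses, momenta and energies of $H$ form the vector $M(\tau)\in V^*$ defined by $\brak{M,\psi}=\int H\psi\dd\xi$.

\begin{proposition}\label{prop:cone}
There are linear coordinates $M=(M_1,M')\in\R\times\R^9$ on $V^*$ with the following property. Let $K$ be large, $r$ small depending on $K$, and $T_0$ small depending on $K$ and $r$. Set
\[
\lambda=\frac K{4\pi},\qquad U=M_1^2+|M'|^2+r^{13/2}\EE,\qquad Z=M_1^2-|M'|^2-r^{13/2}\EE .
\]
Then
\begin{align}
\frac12\frac{\dd U}{\dd\tau}+r^{13/2}\DD&\le\frac{21}{20}\lambda U,\label{eq:upper}\\
\frac12\frac{\dd Z}{\dd\tau}&\ge\frac9{10}\lambda Z+\frac1{20}\lambda U.\label{eq:cone}
\end{align}
At every time $t\le T/2$ there is a datum $h\in\mu\HH_0$ with $Z>0$.
\end{proposition}

The proof has four steps. Step 1 localizes to the beams. Step 2 estimates $\EE$, and Step 3 derives an approximate linear system for $M$. Step 4 combines the two.

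\step{Step 1: Localization}

Let
\[
y_\pm=\frac{\xi\mp e_3}r,\qquad\varphi_\pm(y)=\varphi(\pm e_3+ry),\qquad\sn^2=\sum_\pm|\varphi_\pm|_\sigma^2,\qquad\sd^2=\sum_\pm|\varphi_\pm-P\varphi_\pm|^2_\sigma .
\]
Put $\ell=|\log r|$ and $\Omega_\pm=\{|y_\pm|\le\ell\}$. For $t\le1$ and $r\le1/4$ we have $w\gtrsim r^{20}e^{-|\xi|^2}\gtrsim r^{20}e^{-|y_\pm|^2/8}$. Since $e^{-\ell^2/4}$ is smaller than any power of $r$, it follows that
\begin{equation}\label{eq:tail}
\brak{y_\pm}^3F_\pm\lesssim r^{20}w\qquad\text{outside }\Omega_\pm .
\end{equation}
Moreover $w\lesssim r^{20}$ and $\int w\dd\xi\lesssim r^{20}(r^{-3}+t^{1/2})$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:floor}
\norm{w\varphi}_{L^1}+\norm{w\varphi}_{L^2}\lesssim r^8\EE^{1/2}.
\end{equation}
Set $H_\pm=\mathbf 1_{\Omega_\pm}F_\pm\varphi$. Then $|H-H_+-H_-|\lesssim w|\varphi|$. From the definition of $|\cdot|_\sigma$ and \eqref{eq:tail},
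\begin{equation}\label{eq:core}
\int\brak{y_\pm}^3F_\pm|\varphi|\dd\xi\lesssim\sn,\qquad\norm{H_\pm}_{L^2}\lesssim r^{-3/2}\sn,\qquad\int\brak{y_\pm}^2F_\pm\varphi^2\dd\xi\lesssim\ell^3\sn^2+r^{20}\EE .
\end{equation}
For $\psi$ as in \eqref{eq:V} with coefficients of size at most one, \eqref{eq:tail} and \eqref{eq:floor} give
\begin{equation}\label{eq:pairing}
\brak{M,\psi}=\sum_\pm\int\mu\,\varphi_\pm\,\big(\alpha_\pm+r\beta_\pm\cdot y+r^2\gamma_\pm|y|^2\big)\dd y+O(r^8\EE^{1/2}).
\end{equation}
Thus $|P\varphi_\pm|_\sigma\lesssim r^{-2}(|M|+r^8\EE^{1/2})$, and so
\begin{equation}\label{eq:n}
\sn\lesssim\sd+r^{-2}|M|+r^6\EE^{1/2}.
\end{equation}

\step{Step 2: The weighted energy estimate}

\begin{lemma}\label{lem:energy}
Let $K\ge1$. If $r$ is small depending on $K$, and $T_0$ is small depending on $K$ and $r$, then
\[
\frac12\frac{\dd\EE}{\dd\tau}+\DD+\frac{c_0}2Kr^{-3}\sd^2\le\EE+CKr^{-6}\ell^3|M|^2 .
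\]
\end{lemma}

\begin{proof}
We assume $T_0\le r$. Testing \eqref{eq:H} with $\varphi$ gives
\[
\frac12\frac{\dd\EE}{\dd\tau}=\frac14\EE+\frac12\int\varphi^2\big(\tfrac12\xi\cdot\nabla-\partial_\tau\big)W+K\sum_\pm\int\varphi\,\LL_{F_\pm}H+\int\varphi\,\LL_{\tilde b}H=:\frac14\EE+I_1+K\sum_\pm I_2^\pm+I_3 .
\]
We abbreviate $\mathsf e=r^{-2}\ell^3\sn^2+r\EE$.

Since $(\frac12\xi\cdot\nabla-\partial_\tau)\tilde\mu=0$ and $(\frac12\xi\cdot\nabla-\partial_\tau)\theta\le0$, the floor contributes to $I_1$ with a good sign. Also $|\xi\cdot\nabla F_\pm|\lesssim r^{-1}\brak{y_\pm}^2F_\pm$. Hence $I_1\le C\mathsf e$ by \eqref{eq:core}.

We next record how the collision operator acts on the floor. We have $|\nabla\theta|\lesssim r\theta$ and $|\nabla^2\theta|\lesssim r^2\theta$. Expanding as in \eqref{eq:expand}, and applying the Cauchy-Schwarz inequality to the cross term, we find for $g\ge0$
\[
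\Q(g,w)\le Cw\,\big(r^2a[g]+t^2A[g]\xi\cdot\xi+g\big).
\]
For $g=F_\pm$, both $a[g]$ and $A[g]\xi\cdot\xi$ are $O(r^{-1})$, by \eqref{eq:Av}. For $g=\tilde b$ we have $a[g]\lesssim1$, $t^2A[g]\xi\cdot\xi=tA[b]v\cdot v\lesssim t$, and $g\lesssim t$. Since $wF_\pm\lesssim r^{20}W$, we conclude that
\begin{equation}\label{eq:Qfloor}
\Q(F_\pm,w)\le CrW,\qquad\Q(\tilde b,w)\le CrW .
\end{equation}

To estimate $I_2^+$, put $W'=F_-+w$ and split
\[
I_2^+=\int\varphi\,\LL_{F_+}(F_+\varphi)+\int\varphi\,\Q(F_+,W'\varphi)+\int\varphi\,\Q(W'\varphi,F_+)=:I_{21}+I_{22}+I_{23}.
\]
By scaling and Theorem \ref{thm:guo},
\[
I_{21}\le-c_0r^{-3}|\varphi_+-P\varphi_+|_\sigma^2 .
\]
By \eqref{eq:weight}, $I_{22}\le\frac12\int\varphi^2\Q(F_+,W')$. The matrix $A[F_+]$ is $O(1)$ on $\Omega_-$ and $O(r^{-1})$ everywhere. Moreover $|\nabla^2F_\pm|\lesssim r^{-2}\brak{y_\pm}^2F_\pm$, and $F_+F_-\lesssim r^{20}W$ by \eqref{eq:tail}. Using \eqref{eq:tail} once more,
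\[
\Q(F_+,F_-)\le Cr^{-2}\brak{y_-}^2F_-+CrW .
\]
With \eqref{eq:core} and \eqref{eq:Qfloor}, this gives $I_{22}\le C\mathsf e$. Next,
\[
I_{23}=\int\varphi\,A[W'\varphi]:\nabla^2F_++\int W'F_+\varphi^2,
\]
and the second integral is $O(r^{20}\EE)$. In the first one, $|W'\varphi-H_-|\lesssim w|\varphi|$, so that $A[W'\varphi]=A[H_-]+O(r^8\EE^{1/2})$ by \eqref{eq:floor}. By \eqref{eq:core}, $A[H_-]$ is $O(\sn)$ on $\Omega_+$ and $O(r^{-3/2}\sn)$ everywhere. We use \eqref{eq:core} on $\Omega_+$, and \eqref{eq:tail} and \eqref{eq:floor} outside. The first integral is then at most $Cr^{-2}\sn(\sn+r^8\EE^{1/2})$, and so $I_{23}\le C\mathsf e$. The term $I_2^-$ is symmetric, and altogether
\[
I_2^++I_2^-\le-c_0r^{-3}\sd^2+C\mathsf e .
\]

For $I_3$, note that $\Q(\tilde b,F_\pm)\lesssim r^{-2}\brak{y_\pm}^2F_\pm$. Thus \eqref{eq:weight}, \eqref{eq:core} and \eqref{eq:Qfloor} give
\[
\int\varphi\,\Q(\tilde b,H)\le-\DD+C\mathsf e .
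\]
In the present variables, \eqref{eq:pointwise} and \eqref{eq:b} yield
\[
|\Q(H,\tilde b)|\lesssim t^2\tilde\mu\;a\big[\brak{\sqrt t\,\cdot}^2|H|\big]+t|H| .
\]
The function $\brak{\sqrt t\xi}^4W$ is bounded by $C_r$ in $L^1\cap L^\infty$, so the potential above is at most $C_r\EE^{1/2}$. Furthermore,
\[
\int\tilde\mu|\varphi|\le\EE^{1/2}\Big(\int\frac{\tilde\mu^2}w\Big)^{1/2}\le C_r\EE^{1/2}\Big(\int\brak\xi^4\tilde\mu\Big)^{1/2}\le C_rt^{-7/4}\EE^{1/2}.
\]
Hence $\int\varphi\,\Q(H,\tilde b)\le C_rt^{1/4}\EE$.

Collecting terms and inserting \eqref{eq:n} into $\mathsf e$, we arrive at
\[
\frac12\frac{\dd\EE}{\dd\tau}+\DD+\big(c_0-Cr\ell^3\big)Kr^{-3}\sd^2\le\Big(\frac14+CKr+C_rt^{1/4}\Big)\EE+CKr^{-6}\ell^3|M|^2 .
\]
It remains to take $r$ small, and then $T_0$ small.
\end{proof}

\step{Step 3: The system for the moments}

\begin{lemma}\label{lem:moments}
There is a linear map $\Lambda:V\to V$, independent of all parameters, such that
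\[
\Big|\frac{\dd M}{\dd\tau}-K\Lambda^*M\Big|\lesssim|M|+K\big(r|M|+r^2\sd+r^7\EE^{1/2}\big).
\]
The number $\frac1{4\pi}$ is an algebraically simple eigenvalue of $\Lambda$. The other eigenvalues are $0$ and $-\frac1{8\pi}$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the union of the two balls of radius $1/4$ centered at $\pm e_3$. For $\Theta\in C^3(\overline{\mathcal O})$, let $J\Theta\in V$ be the function \eqref{eq:V} with
\[
\alpha_\pm=\Theta(\pm e_3),\qquad\beta_\pm=\nabla\Theta(\pm e_3),\qquad\gamma_\pm=\tfrac16\Delta\Theta(\pm e_3).
\]
On $\Omega_\pm$ we have
\[
\Theta-J\Theta=r^2q_\pm(y_\pm)+O\big(\norm\Theta_{C^3(\mathcal O)}r^3|y_\pm|^3\big),
\]
where $q_\pm$ is a trace-free quadratic form. Such a form is orthogonal in $\HH_0$ to the collision invariants, so it only sees $\varphi_\pm-P\varphi_\pm$. If $\Theta$ is also bounded on $\R^3$, then \eqref{eq:tail}--\eqref{eq:core} give
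\begin{equation}\label{eq:closure}
\Big|\int H\Theta\dd\xi-\brak{M,J\Theta}\Big|\lesssim\norm\Theta_{C^3(\mathcal O)}\big(r^2\sd+r^3\sn+r^8\EE^{1/2}\big)+\norm\Theta_{L^\infty}r^8\EE^{1/2}.
\end{equation}

Let $\psi\in V$ have coefficients of size at most one. By \eqref{eq:H} and \eqref{eq:weak},
\[
\frac{\dd}{\dd\tau}\brak{M,\psi}=\int H(K\Psi+\Phi)\dd\xi,
\]
where
\[
\Psi(\xi)=\int F(\xi_*)\TT\psi(\xi,\xi_*)\dd\xi_*,\qquad\Phi(\xi)=-\frac12(\psi+\xi\cdot\nabla\psi)+\int\tilde b(\xi_*)\TT\psi(\xi,\xi_*)\dd\xi_* .
\]
The last integral equals $A[\tilde b]:\nabla^2\psi+2\nabla a[\tilde b]\cdot\nabla\psi$ plus convolutions of locally integrable, decaying kernels with the smooth, compactly supported functions $\tilde b\nabla^2\psi$ and $\tilde b\nabla\psi$. So $\norm\Phi_{C^3(\R^3)}\lesssim1$ by \eqref{eq:b}. Also $\norm\Psi_{L^\infty}\lesssim\norm{a[F]}_{L^\infty}\lesssim r^{-1}$.

Suppose now that $|\xi-e_3|\le1/4$. Then $\TT\psi(\xi,\xi_*)=0$ for $|\xi_*-e_3|<1/2$, and for all other $\xi_*$ the function $\TT\psi$ is smooth with bounded derivatives. The same holds near $-e_3$. Therefore
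\[
\norm{\Psi-\Psi_0}_{C^3(\mathcal O)}\lesssim r,\qquad\text{where }\Psi_0(\xi)=\TT\psi(\xi,\mp e_3)\text{ near }\pm e_3 .
\]
Define $\Lambda\psi=J\Psi_0$. The stated estimate follows from \eqref{eq:closure}, applied to $\Psi$ and $\Phi$, and from \eqref{eq:n}.

It remains to compute $\Lambda$. For $\xi$ near $e_3$ and $z=\xi+e_3$,
\[
\Psi_0(\xi)=\frac{\gamma_--\gamma_+}{2\pi|z|}-\frac{z\cdot(\beta_+-\beta_--4\gamma_+e_3)}{2\pi|z|^3},
\]
and there is a symmetric formula near $-e_3$. These functions are harmonic and do not involve $\alpha_\pm$. So $\Lambda$ is block triangular with respect to $(\alpha,\beta,\gamma)$, and its $\alpha$ and $\gamma$ diagonal blocks vanish. Differentiating at $z=2e_3$, we find that the $\beta$ block is
\[
(\beta_+,\beta_-)\longmapsto\frac1{16\pi}\Big((3e_3\otimes e_3-\mathrm{Id})(\beta_+-\beta_-),\ (3e_3\otimes e_3-\mathrm{Id})(\beta_--\beta_+)\Big).
\]
Its eigenvalues are $\frac1{4\pi}$ (once), $-\frac1{8\pi}$ (twice) and $0$ (three times).
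\end{proof}

The unstable rate $K/4\pi$ agrees with \eqref{eq:heuristic} for $d=2$.

\step{Step 4: The invariant cone}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
Using a Jordan form with small off-diagonal entries, choose coordinates $(M_1,M')$ in which
\[
\Lambda^*(M_1,M')=\frac1{4\pi}(M_1,\Lambda'M'),\qquad\Lambda'M'\cdot M'\le\frac1{100}|M'|^2 .
\]
They do not depend on $K$, $r$ or $T$. By Young's inequality, the error in Lemma \ref{lem:moments}, multiplied by $|M|$, is at most
\[
CKr^{15/4}\sd^2+C(1+Kr^{1/4})U .
\]
Put $Y=|M'|^2+r^{13/2}\EE$. Adding $r^{13/2}$ times the inequality of Lemma \ref{lem:energy}, we obtain
\begin{multline*}
\Big|\frac12\frac{\dd M_1^2}{\dd\tau}-\lambda M_1^2\Big|+\frac12\frac{\dd Y}{\dd\tau}+r^{13/2}\DD\\
\le\Big(\frac\lambda{100}+C\big(1+Kr^{1/4}+Kr^{1/2}\ell^3\big)\Big)U-K\Big(\frac{c_0}2r^{7/2}-Cr^{15/4}\Big)\sd^2 .
\end{multline*}
For $K$ large and $r$ small, the right-hand side is at most $\lambda U/20$. Since $U=M_1^2+Y$, this gives \eqref{eq:upper}. Since $Z=M_1^2-Y$, it also gives
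\[
\frac12\frac{\dd Z}{\dd\tau}\ge\lambda M_1^2-\frac\lambda{20}U\ge\frac9{10}\lambda Z+\frac\lambda{20}U,
\]
which is \eqref{eq:cone}.

Finally, take $H=\sum_\pm F_\pm\,p_\pm(y_\pm)$, where $p_\pm$ are collision invariants. Then $\brak{M,\psi}$ is given by the sum in \eqref{eq:pairing} with $p_\pm$ in place of $\varphi_\pm$, up to an error $O(r^8\sum_\pm|p_\pm|_0)$. So we can arrange $M=(1,0)$ with $|p_\pm|_0\lesssim r^{-2}$. Then $\EE\le2\sum_\pm|p_\pm|_0^2\lesssim r^{-4}$, and $Z\ge1-Cr^{5/2}>0$.
\end{proof}

\section{The Linearized Equation at the Initial Time}\label{sec:linear}

Given $N\ge4$, we now fix $K$, $r$ and $T_0$ as in Proposition \ref{prop:cone}, with $K$ so large that
\[
\kappa:=\tfrac34\lambda\ge N+1 .
\]
From here on, constants may depend on $K$, $r$ and $T$. Let $X$ be the Banach space of functions $h=\mu\psi$ such that $\psi\in C((0,\infty);\HH_0)$, $P\psi(t)=0$ for all $t$, and
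\[
\norm h_X^2=\sup_{t>0}\omega^{-2\kappa}|\psi|_0^2+\int_0^\infty\omega^{-2\kappa}|\psi|^2_\sigma\dd t<\infty .
\]
Let $X'$ be the space of $R$ that annihilate the collision invariants for almost every $t$ and satisfy
\[
\norm R_{X'}^2=\int_0^\infty\omega^{-4\kappa}\norm R_*^2\dd t<\infty .
\]

\begin{proposition}\label{prop:linear}
\begin{enumerate}
\item[(a)] There is $h_{\rm lin}\in X$ with $\norm{h_{\rm lin}}_X=1$ and $\partial_th_{\rm lin}=\LL_Bh_{\rm lin}$ on $(0,\infty)$.
\item[(b)] There is a bounded linear map $\mathcal G:X'\to X$ such that $h=\mathcal GR$ solves $\partial_th=\LL_Bh+R$ on $(0,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first compare the norms of Section \ref{sec:instability} with those of $X$.

\step{Step 1: Comparison of norms}

Let $t\le T/2$ and $\rho=W/\tilde\mu=F/\tilde\mu+r^{20}\theta$. Then $r^{20}t^2\le\rho\le C$ and $|\nabla_\xi^2\rho|\le C$. As $\rho$ is positive, it follows that $|\nabla_\xi\rho|^2\le C\rho$. We have $\psi=h/\mu=t^{-1}\rho\varphi$, $\dd v=t^{3/2}\dd\xi$, $A[b]\ge\frac12A[\mu]$ and $U\simeq\EE$. Changing variables, we obtain
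\begin{equation}\label{eq:norms}
|\psi|_0^2\le Ct^{-1/2}U,\qquad|\psi|_\sigma^2+\big|\varphi(\cdot/\sqrt t)\big|_\sigma^2\le Ct^{-3/2}(U+\DD).
\end{equation}

Later times cause no difficulty. Suppose that $\partial_th=\LL_Bh+R$ with $R\in X'$ and $P\psi=0$. On $[T/2,T]$ we use Lemma \ref{lem:cauchy}. For $t\ge T$ we have $B=\mu$, and Theorem \ref{thm:guo} gives $\frac12\frac{\dd}{\dd t}|\psi|_0^2+c_0|\psi|_\sigma^2\le\norm R_*|\psi|_\sigma$. Since $2\kappa+\frac12\le\frac95\lambda$, these facts and \eqref{eq:norms} imply
\begin{equation}\label{eq:X}
\norm h_X^2\le C\Big(\sup_{t\le T/2}t^{-9\lambda/5}U+\int_0^{T/2}t^{-9\lambda/5}(U+\DD)\frac{\dd t}t+\norm R_{X'}^2\Big).
\end{equation}

\step{Step 2: A non-zero solution that vanishes at $t=0$}

Let $\tau_0=\log(T/2)$ and $\tau_n=\tau_0-n$. Solve the homogeneous equation on $[\tau_n,\tau_0]$ from a datum with $Z>0$, and denote the corresponding quantities by $h_n,U_n,Z_n,\DD_n$. By \eqref{eq:cone}, $Z_n$ stays positive, so we may normalize $Z_n(\tau_0)=1$. Multiplying \eqref{eq:cone} by $t^{-9\lambda/5}$ and integrating gives
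\[
\int_{\tau_n}^{\tau_0}t^{-9\lambda/5}U_n\dd\tau\le C,
\]
uniformly in $n$. Now multiply \eqref{eq:upper} by $t^{-9\lambda/5}\min(\tau-\tau_n,1)$ and integrate. This yields
\begin{equation}\label{eq:uniform}
\sup_{[\tau_n+1,\tau_0]}t^{-9\lambda/5}U_n+\int_{\tau_n+1}^{\tau_0}t^{-9\lambda/5}(U_n+\DD_n)\dd\tau\le C .
\end{equation}
Along a diagonal subsequence, $h_n/\mu$ converges weakly in $\HH_0$ at each of the times $\tau_j$. The solution map of Lemma \ref{lem:cauchy} is linear and bounded, hence weakly continuous. So the limit $h$ is a solution on $(0,T/2]$, and it satisfies \eqref{eq:uniform} on $(-\infty,\tau_0]$ by lower semicontinuity. Each $h_n$ has $M_1(\tau_0)^2\ge1$, and $M_1$ is a continuous linear functional. Therefore $h\ne0$.

Extend $h$ to $(0,\infty)$ by Lemma \ref{lem:cauchy}. Its mass, momentum and energy are constant, and they tend to $0$ as $t\to0$ by \eqref{eq:norms} and \eqref{eq:uniform}. So they vanish, and \eqref{eq:X} shows that $h\in X$. This proves (a).

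\step{Step 3: The inhomogeneous problem}

By density, it suffices to consider $R\in X'$ that vanishes near $t=0$. Let $h$ be the solution that also vanishes near $t=0$. It has zero mass, momentum and energy. Equation \eqref{eq:H} acquires the term $t^2R(t,\sqrt t\xi)$. By \eqref{eq:norms}, its pairing with $\varphi$ is at most
\[
t^{1/2}\norm R_*\big|\varphi(\cdot/\sqrt t)\big|_\sigma\le Ct^{-1/4}\norm R_*(U+\DD)^{1/2}.
\]
Its contribution to $\dd M/\dd\tau$ is at most $C\norm R_*$. So \eqref{eq:upper} and Young's inequality give
\[
\frac{\dd U}{\dd\tau}+r^{13/2}\DD\le\frac{11}5\lambda U+Ct^{-1/2}\norm R_*^2 .
\]
Multiply by $t^{-5\lambda/2}$ and integrate. Since $\frac52\lambda+\frac32\le3\lambda=4\kappa$, we get
\[
\sup_{t\le T/2}t^{-5\lambda/2}U+\int_0^{T/2}t^{-5\lambda/2}(U+\DD)\frac{\dd t}t\le C\int_0^{T/2}t^{-5\lambda/2-3/2}\norm R_*^2\dd t\le C\norm R_{X'}^2 .
\]
Together with \eqref{eq:X}, this proves (b).
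\end{proof}

\section{Non-uniqueness: Proof of Theorem \ref{thm:main}}\label{sec:nonlinear}

Steps 1 to 3 prove Proposition \ref{prop:main}, with $B$ and $S$ from Lemma \ref{lem:background}. Steps 4 and 5 deduce Theorem \ref{thm:main} and Corollary \ref{cor:contraction}.

\step{Step 1: A curve of solutions}

The function $f=B+h$ solves \eqref{eq:landau} exactly when
\begin{equation}\label{eq:h}
\partial_th=\LL_Bh+\Q(h,h)=\Q(f,h)+\Q(h,B).
\end{equation}
By Lemma \ref{lem:trilinear} and \eqref{eq:weak}, the symmetric bilinear map $(h,h')\mapsto\Q(h,h')+\Q(h',h)$ is bounded from $X\times X$ to $X'$. For $|s|\le s_0$ and $s_0$ small, the contraction principle therefore gives $h_s\in X$ with
\[
h_s=s\,h_{\rm lin}+\mathcal G\Q(h_s,h_s),\qquad\norm{h_s}_X\le2|s| .
\]
Each $h_s$ solves \eqref{eq:h}. The fixed point equation shows that $h_s$ determines $s$, so the functions $f_s=B+h_s$ are pairwise distinct. They satisfy \eqref{eq:normalization}. We drop the index $s$ in the next two steps, and decrease $s_0$ when needed.

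\step{Step 2: Smoothness}

By \eqref{eq:compare} and \eqref{eq:Bbounds}, for $s_0$ small,
\begin{equation}\label{eq:elliptic}
\tfrac14A[\mu]\le A[f]\le CA[\mu]\qquad\text{for all }t>0 .
\end{equation}
We claim that for every $j\ge0$ there are $C_j$ and $N_j$ with
\begin{equation}\label{eq:derivatives}
|\nabla^jh|\le C_j|s|\,\omega^{\kappa-1-j/2}\brak v^{N_j}\mu^{1/2}.
\end{equation}
Fix $(t_0,v_0)$. Put $\varrho=(\omega(t_0)/2)^{1/2}\brak{v_0}^{-4}$ and $\Sigma=A[\mu](v_0)^{1/2}$, and use the variables
\[
(t,v)=(t_0+\varrho^2t',\ v_0+\varrho\Sigma x),\qquad-1<t'\le0,\quad|x|<1 .
\]
On this cylinder, $\omega$, $\mu$ and $A[\mu]$ are comparable to their values at $(t_0,v_0)$; for $A[\mu]$ this follows from \eqref{eq:Amu}. Also $|\Sigma|\le C$, $|\Sigma^{-1}|\le C\brak{v_0}^{3/2}$ and $\det\Sigma\simeq\brak{v_0}^{-5/2}$. By \eqref{eq:elliptic}, the equation
\[
\partial_th=\nabla\cdot\big(A[f]\nabla h-h\nabla a[f]\big)+Bh+A[h]:\nabla^2B
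\]
becomes uniformly parabolic, with constants independent of $(t_0,v_0)$.

The new zero-order coefficient $\varrho^2B$ is bounded. The new drift $\varrho\Sigma^{-1}\nabla a[f]$ is bounded in $L^\infty_{t'}L^6_x$, by \eqref{eq:Bbounds} and $\norm{\nabla a[h]}_{L^6}\le C\norm h_{L^2}$. Moreover $|A[h]|\le C|s|\omega^\kappa$. The local maximum estimate \cite[Chapter III, \S8]{LSU} bounds $|h|$ on a smaller cylinder by
\[
C|s|\omega^\kappa\Big((\varrho^3\det\Sigma)^{-1/2}\mu(v_0)^{1/2}+\varrho^2\omega^{-2}\brak{v_0}^2\mu(v_0)\Big).
\]
This proves \eqref{eq:derivatives} for $j=0$.

Suppose \eqref{eq:derivatives} holds up to order $j$. Split $\mathsf k$ smoothly at $|z|\simeq\omega^{1/2}$. For $1\le i\le j+1$, put one derivative on the inner part and the others on $h$. Put all $i$ derivatives on the outer part, and use $\norm h_{L^2}\le C|s|\omega^\kappa$ there. This gives
\[
|\nabla^iA[h]|\le C|s|\,\omega^{\kappa-i/2},\qquad 0\le i\le j+1 .
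\]
Now write the equation as $\partial_th=A[f]:\nabla^2h+(f+B)h+A[h]:\nabla^2B$. In the new variables, the leading coefficients have $j+1$ bounded $x$-derivatives, and the zero-order coefficient has $j$. The inhomogeneous term and its first $j$ derivatives are bounded by $C|s|\omega^{\kappa-1}\mu(v_0)^{1/2}$. We apply the interior $W^{2,q}$ estimates for coefficients that are measurable in time \cite{Krylov}, with $q>5$, successively to the derivatives of order $0,\dots,j$. By the parabolic Sobolev embedding, they bound $\nabla_x^{j+1}h$ pointwise. Returning to the variable $v$ gives \eqref{eq:derivatives} at order $j+1$.

Since $\kappa-1\ge N$, \eqref{eq:derivatives} implies \eqref{eq:flat}. By interpolation, $h\in C((0,\infty);\Sch)$. As $\Q:\Sch\times\Sch\to\Sch$ is continuous, \eqref{eq:h} then gives $h\in C^\infty((0,\infty);\Sch)$.

\step{Step 3: Positivity}

Let $t\le T$. By Step 2, $|h|\le C|s|t^4\mu^{1/4}$. Hence \eqref{eq:pointwise} and \eqref{eq:Bbounds} give $|\Q(h,B)|\le C|s|t^2\mu$. For $|v|\ge1$, $f$ is bounded uniformly in $t$, so $|\Q(f,\mu)|\le C_2\mu$ there. Set
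\[
k(t)=C_1|s|t^2e^{C_2t},\qquad u=\pm h-k\mu .
\]
If $C_1$ is large, then $u\le0$ for $|v|\le1$, while for $|v|\ge1$
\[
\partial_tu-\Q(f,u)=\pm\Q(h,B)+k\Q(f,\mu)-k'\mu\le0 .
\]
Test with $\eta=(u/\mu)_+$, which belongs to $\HH_0\cap\HH_\sigma$ for almost every $t$ and vanishes for $|v|\le1$. By \eqref{eq:weight} and \eqref{eq:elliptic},
\[
\frac{\dd}{\dd t}|\eta|_0^2\le\int\eta^2\Q(f,\mu)\dd v\le C_2|\eta|_0^2 .
\]
Since $|\eta|_0\le|h/\mu|_0\to0$ as $t\to0$, we get $\eta=0$. Thus $|h|\le k\mu\le\mu/4$ on $(0,T]$, if $s_0$ is small.

For $t\ge T$ we have $\partial_tf=\Q(f,f)$, and $|\Q(f,\mu)|\le C_3\mu$ on all of $\R^3$. The same comparison argument gives
\[
\tfrac12e^{-C_3(t-T)}\mu\le f\le2e^{C_3(t-T)}\mu .
\]
This completes the proof of Proposition \ref{prop:main}.

\step{Step 4: Proof of Theorem \ref{thm:main}}

Apply Proposition \ref{prop:main} with $N=4$. After decreasing $s_0$, depending on $T$, we have $|f_s-B|\le\min(t,T)\mu^{1/4}$ by \eqref{eq:flat}. Then \eqref{eq:BS} gives $\norm{f_s(t)}_{L^\infty}\le C(1+1/t)$. For $1\le q\le3/2$ and $k\ge0$ it also gives
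\[
\norm{f_s(t)-\mu}_{L^q_k}\le C(q,k)\min(t,T)^{\frac3{2q}-1},\qquad\norm{S(t)}_{L^q_k}\le C(q,k)\,t^{\frac3{2q}-2}\,\mathbf 1_{t\le T}.
\]
These constants do not depend on $T$. So the initial datum is attained in the required sense. Since $\frac3{2p}>1$, all bounds in the theorem hold once $T$ is small.

It remains to check \eqref{eq:entropy}. For $t>0$, the function $f=f_s$ is a positive Schwartz function with $|\log f|\le C(t)\brak v^2$. The usual computation then gives
\[
\frac{\dd}{\dd t}\int f\log f\dd v=-D(f)+\int S\log f\dd v .
\]
For $t\le T$ we have $\mu/4\le f\le C/t$, so $|\log f|\le C\brak v^2+|\log t|$. Hence
\[
\Big|\int(f\log f-\mu\log\mu)\dd v\Big|\le Ct^{1/2}(1+|\log t|),\qquad\int|S\log f|\dd v\le Ct^{-1/2}(1+|\log t|).
\]
We integrate from $t_1$ to $t$ and let $t_1\to0$, using $D\ge0$. This proves \eqref{eq:entropy}. \qed

\step{Step 5: Proof of Corollary \ref{cor:contraction}}

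The norm $\norm\cdot$ is bounded by finitely many Schwartz seminorms. By \eqref{eq:flat}, we can choose $N$ so large that $h=f_{s_0}-f_0$ satisfies $\norm{h(t)}\to0$ as $t\to0$. As in Step 4, choose $T$ and $s_0$ so that $f_{s_0}(t)$ and $f_0(t)$ stay within $\delta$ of $\mu$ in $L^p_m$.

Suppose the corollary fails, and fix $t>0$. Let $f$ and $g$ be the solutions without source that start from $f_{s_0}(t)$ and $f_0(t)$. They are $C^1$ in time with values in $\Sch$, up to the initial time; see \cite{HST} and \cite[Theorem 2.1]{GGL}. Since $S$ cancels in the equation for $h$,
\[
f(\varepsilon)-g(\varepsilon)=h(t)+\varepsilon\,\partial_th(t)+o(\varepsilon)=h(t+\varepsilon)+o(\varepsilon)\qquad\text{in }\Sch .
\]
Thus $\norm{h(t+\varepsilon)}\le e^{L\varepsilon}\norm{h(t)}+o(\varepsilon)$ as $\varepsilon\downarrow0$. The locally Lipschitz function $e^{-Lt}\norm{h(t)}$ is therefore non-increasing. It tends to $0$ as $t\to0$, so $h=0$. This contradicts $f_{s_0}\ne f_0$. \qed

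\section{Uniqueness at the Critical Exponent: Proof of Theorem \ref{thm:uniqueness}}\label{sec:uniqueness}

Let $h=f-g$ and $\bar f=(f+g)/2$. Then $\partial_th=\LL_{\bar f}h$, and the source plays no further role.

\step{Step 1: An inequality for the potential}

By H\"older's inequality, $\norm h_{L^1_1}\le C\norm h_{L^{3/2}_{9/2}}$, which tends to $0$ as $t\to0$. The mass of $h$ is constant, so it is zero. Put
\[
q=\frac{|z|}{8\pi}*h,\qquad u=a[h],\qquad\text{so that}\qquad A[h]=\nabla^2q,\quad u=\Delta q,\quad h=-\Delta u .
\]
Since $h$ has zero mass, $\nabla^jq=O(\brak v^{-j})$ for each $t>0$. This justifies the integrations by parts below. By Plancherel's theorem and $|\hat h(\xi)|\le C\min(1,|\xi|)\norm h_{L^1_1}$,
\begin{equation}\label{eq:u0}
\norm{\nabla^2q}_{L^2}=\norm u_{L^2}\le C\norm h_{L^1_1}\longrightarrow0\qquad\text{as }t\to0 .
\end{equation}
Write $A=A[\bar f]$ and $a=a[\bar f]$. By \eqref{eq:weak},
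\[
\frac12\frac{\dd}{\dd t}\norm u_{L^2}^2=-\int q\,\partial_th=\int\Delta u\;A:\nabla^2q-\int\bar f\,|\nabla^2q|^2+2\int(\Delta u\nabla a+\Delta a\nabla u)\cdot\nabla q .
\]
The second term is non-positive. In the third,
\[
\Delta u\nabla a+\Delta a\nabla u=\nabla\cdot\big(\nabla u\otimes\nabla a+\nabla a\otimes\nabla u-(\nabla u\cdot\nabla a)\mathrm{Id}\big),
\]
so that term equals $-4\int\nabla^2q\,\nabla u\cdot\nabla a+2\int u\,\nabla u\cdot\nabla a$. Three integrations by parts turn the first term into
\[
-\int A\nabla u\cdot\nabla u-\int\partial_kA_{ij}\,\big(\partial_ku\,\partial_{ij}q+\partial_iu\,\partial_{jk}q\big)+\int\partial_iA_{ij}\,\partial_ku\,\partial_{jk}q .
\]

The functions $\bar f(t)$ form a compact subset of $L^{3/2}_{9/2}\setminus\{0\}$. So they carry a fixed amount of mass in a fixed ball, and are uniformly integrable. The standard lower bound $A\ge c\brak v^{-3}\mathrm{Id}$, see \cite{Desvillettes}, uses only these two facts. We conclude that
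\begin{equation}\label{eq:uenergy}
\frac12\frac{\dd}{\dd t}\norm u^2_{L^2}+c\int\brak v^{-3}|\nabla u|^2\le\mathcal R(A),
\end{equation}
where $\mathcal R(A)$ is a fixed linear combination of integrals $\int\partial_kA_{ij}\,\partial^\alpha q\,\partial^\beta q$ with $|\alpha|=2$ and $|\beta|=3$.

\step{Step 2: The remainder}

Let $\varepsilon>0$. By compactness, $\bar f=\bar f_1+\bar f_2$, where $\bar f_1$ is bounded in $C^2$ with support in a fixed ball and $\norm{\brak v^3\bar f_2}_{L^{3/2}}\le\varepsilon$, uniformly in $t$. Write $\mathsf k=\mathsf k_1+\mathsf k_2$, where $\mathsf k_1$ is smooth with bounded derivatives, $\mathsf k_2$ is supported in the unit ball, and $|\nabla\mathsf k_2|\le C|z|^{-2}$. Put $A''=\mathsf k_2*\bar f_2$ and $A'=A-A''$. Then $|\nabla A'|+|\nabla^2A'|\le C_\varepsilon$.

Each product $\partial^\alpha q\,\partial^\beta q$ is a divergence of quadratic expressions in $\nabla^2q$. To see this, number the five derivatives from $1$ to $5$. For a pair $I\subset\{1,\dots,5\}$, let $X_I=\partial_Iq\,\partial_{I^c}q$. If $I$ and $J$ are disjoint pairs and $n$ is the remaining index, then $X_I+X_J=\partial_n(\partial_Iq\,\partial_Jq)$. The alternating sum of these identities along the cycle $12,34,51,23,45,12$ is $2X_{12}$. Integrating by parts, we obtain
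\[
|\mathcal R(A')|\le C_\varepsilon\norm u_{L^2}^2 .
\]

For $A''$, let $O_n\subset O_n^*$ be the balls of radii $1$ and $2$ centered at $n\in\mathbb Z^3$. The Hardy-Littlewood-Sobolev inequality gives $\norm{\nabla A''}_{L^3(O_n)}\le C\varepsilon\brak n^{-3}$. Caccioppoli's inequality for $\Delta\partial_{ij}q=\partial_i(\partial_ju)$ and the Sobolev embedding give
\[
\norm{\nabla^2q}_{L^6(O_n)}+\norm{\nabla^3q}_{L^2(O_n)}\le C\big(\norm{\nabla u}_{L^2(O_n^*)}+\norm{\nabla^2q}_{L^2(O_n^*)}\big).
\]
Using H\"older's inequality on each ball and summing over $n$,
\[
|\mathcal R(A'')|\le C\varepsilon\Big(\int\brak v^{-3}|\nabla u|^2+\norm u_{L^2}^2\Big).
\]
For $\varepsilon$ small, \eqref{eq:uenergy} becomes $\frac{\dd}{\dd t}\norm u^2_{L^2}\le C_\varepsilon\norm u_{L^2}^2$. By \eqref{eq:u0} and Gr\"onwall's lemma, $u=0$. Hence $f=g$. \qed

\appendix
\section{The Trilinear Estimate}\label{app}

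\step{Proof of Lemma \ref{lem:trilinear}}

Let $g=\mu\psi_1$, and assume $|\psi_1|_0=1$. For a test function $\psi$,
\[
\int\psi\,\Q(g,\mu\psi_2)=-\int\mu A[g]\nabla\psi_2\cdot\nabla\psi+\int\mu\psi_2\,A[g]v\cdot\nabla\psi+\int\mu\psi_2\,\nabla a[g]\cdot\nabla\psi .
\]
Since $\mathsf k\ge0$, we have $|A[g]x\cdot x'|^2\le(A[|g|]x\cdot x)(A[|g|]x'\cdot x')$. By \eqref{eq:compare} and $A[\mu]v\cdot v\le C\brak v^{-1}$, the first two integrals are at most $C|\psi_2|_\sigma|\psi|_\sigma$. By \eqref{eq:Amu}, the third is at most
\[
C|\psi|_\sigma\Big(\int\mu\psi_2^2\brak v^3|\nabla a[g]|^2\Big)^{1/2}.
\]
Now $|\nabla a[g]|\le C\brak v^{-2}+g_1$, where $g_1=(|z|^{-2}\mathbf 1_{|z|\le1})*|g|$. The term $C\brak v^{-2}$ contributes at most $C|\psi_2|^2_\sigma$ to the last integral. Young's convolution inequality gives $\norm{\brak v^4g_1}_{L^3}\le C\norm{\brak v^4g}_{L^2}\le C$. By the H\"older and Sobolev inequalities,
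\[
\int\mu\psi_2^2\brak v^3g_1^2\le C\norm{\brak v^{-5/2}\mu^{1/2}\psi_2}_{L^6}^2\le C\int\mu\big(\brak v^{-5}|\nabla\psi_2|^2+\brak v^{-3}\psi_2^2\big)\le C|\psi_2|_\sigma^2 .
\]
This proves the lemma. \qed

\end{document}
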